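\documentclass[reqno]{amsart}

\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem*{example}{Example}

\begin{document}
\title[Multiple zeros of integer polynomials]{Neither classical bound for multiple zeros of integer polynomials is sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
How large can the multiplicity of a non-zero root of an integer polynomial be, given its degree $N$ and its height $H$? The theorems of Schur and of Erd\H{o}s and Tur\'an give an upper bound, and the box principle gives a lower bound. We improve the order of magnitude of both. There are polynomials with coefficients in $\{-1,0,1\}$ that vanish at $1$ to order at least $c\sqrt{N\log\log N/\log N}$, which beats the bound $c\sqrt{N/\log N}$ going back to Bloch and P\'olya. For $H\geq N$ we reduce the gap between the two bounds from the square root of a logarithm to the square root of a double logarithm. Both improvements come from one electrical network on the squarefree integers, whose conductances are given by resultants of cyclotomic polynomials.
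\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the extent to which the zeros of a polynomial with integer coefficients can pile up at a single point.

For $P(z)=\sum_{k=0}^N a_kz^k$ write
\[
H(P)=\max_k|a_k|,\qquad \|P\|=\max_{|z|=1}|P(z)|,
\]
and, when $a_0a_N\neq0$,
\[
L_N(P)=\log\sum_{k=0}^N|a_k|-\frac12\log|a_0a_N| .
\]
Hughes and Nikeghbali \cite{HN}, complementing Erd\H{o}s and Tur\'an \cite{ET}, showed that the zeros spread out uniformly near the unit circle as soon as $L_N(P)=o(N)$, and that $L_N(P)/N$ controls the rate. The most concentrated departure from uniformity is a multiple zero. Let $m(N,H)$ be the largest multiplicity of a non-zero root of a non-zero polynomial $P\in\Z[z]$ with $\deg P\leq N$ and $H(P)\leq H$. All constants in this paper, including those implied by $\ll$, $\gg$ and $\asymp$, are absolute.

\begin{thm}\label{thm:main}
Let $N$ and $H$ be positive integers, and suppose that $Y:=N/\log(2H)$ is at least $16$. Then
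\begin{equation}\label{eq:mainlower}
m(N,H)\gg\sqrt{\frac{N\log(2H)}{\log Y}}\;\sqrt{\log\log Y},
\end{equation}
and a multiplicity of this size occurs at $z=1$. If also $H\geq N$, then
\begin{equation}\label{eq:mainupper}
m(N,H)\ll\sqrt{\frac{N\log(2H)}{\log Y}}\;\log\log Y .
\end{equation}
In particular, for large $N$,
\[
m(N,1)\gg\sqrt{\frac{N\log\log N}{\log N}},\qquad
\sqrt{N\log\log N}\ll m(N,N)\ll\sqrt N\,\log\log N .
\]
\end{thm}

This should be compared with the following two classical estimates.

\begin{thm}[Schur, Erd\H{o}s--Tur\'an; Bloch--P\'olya, Bombieri--Vaaler]\label{thm:classical}
\hfill
\begin{enumerate}
\item If $P$ has complex coefficients, $a_0a_N\neq0$, and $P$ has a zero of multiplicity $m$ on the unit circle, then $L_N(P)\gg m^2/N$.
\item If $1\leq m\leq N/16$, there is a non-zero $P\in\Z[z]$ of degree less than $N$, divisible by $(z-1)^m$, with $\log H(P)\ll (m^2/N)\log(N/m)$.
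\end{enumerate}
\end{thm}

The two parts differ by a factor $\log(N/m)$. We shall deduce Theorem~\ref{thm:main} from an improvement of each.

\begin{thm}\label{thm:construct}
If $1\leq m\leq N/16$, there is a non-zero $P\in\Z[z]$ of degree less than $N$, divisible by $(z-1)^m$, with
\[
\log H(P)\ll\frac{m^2}{N}\,\frac{\log(N/m)}{\log\log(N/m)} .
\]
\end{thm}

\begin{thm}\label{thm:bound}
Let $1\leq m\leq N/16$. If a non-zero $P\in\Z[z]$ of degree at most $N$ has a non-zero root of multiplicity at least $m$, then
\[
\log\|P\|\gg\frac{m^2}{N}\,\frac{\log(N/m)}{(\log\log(N/m))^2} .
\]
\end{thm}

The problem is as old as the study of random polynomials. The box principle argument behind Theorem~\ref{thm:classical}(2) goes back to Bloch and P\'olya \cite{BP}, and Bombieri and Vaaler \cite{BV} gave it a precise form through the geometry of numbers. For coefficients in $\{-1,0,1\}$ it yields a zero of order $c\sqrt{N/\log N}$ at $1$. In the other direction, Borwein, Erd\'elyi and K\'os \cite{BEK} proved that the order of such a zero is $O(\sqrt N)$. Finding the true order is one of the open problems in Borwein's book \cite{Bor}. See \cite{BM} for computations, \cite{Erd} for a survey, and \cite{AGGK} for a recent use of these two bounds. To our knowledge the order of the lower bound had not been improved before.

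Theorem~\ref{thm:classical}(1) follows from \cite{Schur} or \cite{ET}, and for complex coefficients it has the right order \cite{AM}. Similarly, among complex polynomials with $|a_0|=1$ and $H(P)\leq H$, the largest multiplicity at $1$ has order $\sqrt{N\log(2H)}$ in the range of Theorem~\ref{thm:main} \cite{BEK2}. So \eqref{eq:mainupper} depends on the coefficients being integers. Bombieri and Vaaler \cite{BV} observed that an integer polynomial of small height that vanishes to high order at $1$ must vanish at other roots of unity too. They used this to improve the constant in Schur's inequality, and further improvements of the constant are due to Amoroso \cite{Am} and Dubickas \cite{Dub}. Boyd \cite{Boyd} used the same phenomenon for coefficients $\pm1$, where a parity obstruction changes the problem completely.

Our starting point is this observation of Bombieri and Vaaler. We also borrow from work on the integer Chebyshev problem (see \cite{Pri}) the idea that prescribing additional factors can improve the outcome of Minkowski's theorem. The new step is to treat at once the roots of unity of all squarefree orders $q\leq Q$, with $Q$ close to $N/m$. At this value of $Q$ the leading terms in the relevant inequalities cancel, and what remains is the Laplacian of an electrical network. The effective conductance between the vertex $1$ and the bulk of this network has order $\log Q/\log\log Q$, although the edges at $1$ have total conductance about $\log Q$. The upper bound for the effective conductance gives Theorem~\ref{thm:construct}, and the lower bound gives Theorem~\ref{thm:bound}. We obtain these bounds by the principles of Dirichlet and Thomson \cite{LP}, in a form that needs no knowledge of networks.

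Section~\ref{sect:estimates} contains the analytic, arithmetic and network estimates. In Section~\ref{sect:results} we combine them to prove the theorems, and we give some examples.

\section{Basic estimates}\label{sect:estimates}

Let
\[
M(P)=\exp\left(\frac1{2\pi}\int_0^{2\pi}\log|P(e^{i\theta})|\,d\theta\right)
\]
be the Mahler measure. It is multiplicative and at most $\|P\|$. By Jensen's formula, $M(P)\geq1$ for non-zero $P\in\Z[z]$. We begin with a form of Schur's inequality that takes account of all the zeros on the circle.

\begin{lem}\label{lem:analytic}
Let $P\neq0$ be a complex polynomial of degree at most $N$, and let $m_\zeta$ be its order of vanishing at $\zeta$. Then
\begin{equation}\label{eq:budget}
\sum_{|\zeta|=1}m_\zeta^2\leq24N\log\frac{\|P\|}{M(P)} .
\end{equation}
Also, for $|\zeta|=1$ and $s\geq1$,
\begin{equation}\label{eq:taylor}
\frac{|P^{(s)}(\zeta)|}{s!}\leq\|P\|\left(\frac{eN}{s}\right)^s .
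\end{equation}
\end{lem}

\begin{proof}
By the maximum principle, $|P|\leq\|P\|(1+r)^N\leq\|P\|e^{Nr}$ on any disc of radius $r$ centred on the unit circle. Cauchy's estimate with $r=s/N$ gives \eqref{eq:taylor}.

For $|z|=1$, let $E(z)$ be the sum of $m_\zeta$ over the zeros $\zeta$ with $|\zeta|=1$ and $|z-\zeta|\leq m_\zeta/(e^2N)$. Suppose $E(z)>0$ and put $r=E(z)/N$. The zeros counted by $E(z)$ all lie within $r/e^2$ of $z$. Jensen's formula on the disc of centre $z$ and radius $r$ therefore gives
\[
\log|P(z)|\leq\log\|P\|+Nr-2E(z)=\log\|P\|-E(z).
\]
The resulting inequality also holds when $E(z)=0$. The mean of $E$ over the circle is at least $\sum m_\zeta^2/(\pi e^2N)$, and $\pi e^2<24$. Integrating proves \eqref{eq:budget}.
\end{proof}

We now introduce the network. Fix a real number $Q\geq16$, and let $\cS$ be the set of squarefree positive integers $q\leq Q$. The letter $p$ always denotes a prime, and $\varphi$ is Euler's function. An \emph{edge} is a pair $(q,qp)$ of elements of $\cS$. For real functions $f,g$ on $\cS$ put
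\begin{align*}
\av f&=\sum_{q\in\cS}\frac{f(q)}{\varphi(q)},\\
\cD(f,g)&=\sum_{\text{edges }(q,qp)}\frac{\log p}{\varphi(qp)}\bigl(f(qp)-f(q)\bigr)\bigl(g(qp)-g(q)\bigr),\\
\Delta f(q)&=\sum_{p\mid q}\bigl(f(q/p)-f(q)\bigr)\log p+\sum_{\substack{p\nmid q\\ p\leq Q/q}}\bigl(f(qp)-f(q)\bigr)\frac{\log p}{p-1},
\end{align*}
and write $\cD(f)=\cD(f,f)$. Collecting the two terms that belong to each edge gives
\begin{equation}\label{eq:green}
\av{g\,\Delta f}=-\cD(f,g).
\end{equation}
Let $p_-(q)$ be the least prime factor of $q$, with the convention $p_-(1)=Q$, and let
\[
\rho(q)=\sum_{p\mid q}\frac{\log p}{p-1}.
\]
We shall use Mertens' estimates
\begin{equation}\label{eq:mertens}
\sum_{p\leq x}\frac{\log p}{p-1}=\log x+O(1),\qquad \prod_{p\leq x}\frac p{p-1}\asymp\log(2x)\qquad(x\geq1),
\end{equation}
and their consequence $\sum_{p\leq Q}1/p\ll\log\log Q$.

Suppose that an integer $m_q\geq0$ is given for each $q\in\cS$. With $\Phi_q$ the $q$th cyclotomic polynomial, put
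\[
G=\prod_{q\in\cS}\Phi_q^{m_q},\qquad w(q)=\varphi(q)m_q .
\]
For a primitive $q$th root of unity $\zeta$, write $m_\zeta=m_q$ and $G_\zeta(z)=G(z)/(z-\zeta)^{m_q}$. Define
\begin{equation}\label{eq:AB}
A_q=\sum_{\zeta:\,\Phi_q(\zeta)=0}\log|G_\zeta(\zeta)|,\qquad B_q=w(q)\log\frac{6N}{m_q}-A_q .
\end{equation}
Here and below, a term $x\log(a/x)$ is read as $0$ when $x=0$. The numbers $B_q$ control both halves of the problem.

\begin{lem}\label{lem:twouses}
\hfill
\begin{enumerate}
\item Let $P\in\Z[z]$ be non-zero, of degree at most $N$, and let $m_q$ be the exact multiplicity of $\Phi_q$ in $P$ for every $q\in\cS$. Then $B_q\geq-\varphi(q)\log\|P\|$ for every $q\in\cS$.
\item For any choice of the $m_q$ with $1\leq d:=\deg G<N$, there is a non-zero multiple $P\in\Z[z]$ of $G$, of degree less than $N$, with
\[
\log H(P)\leq\frac1{2(N-d)}\sum_{q\in\cS}m_qB_q .
\]
\end{enumerate}
\end{lem}

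\begin{proof}
(1) Since $G$ is monic, $P=GR$ with $R\in\Z[z]$. The product of $R(\zeta)$ over the primitive $q$th roots of unity is a non-zero integer, and $P^{(m_q)}(\zeta)/m_q!=G_\zeta(\zeta)R(\zeta)$. So \eqref{eq:taylor} gives
\[
A_q\leq\sum_{\zeta:\,\Phi_q(\zeta)=0}\log\frac{|P^{(m_q)}(\zeta)|}{m_q!}\leq\varphi(q)\log\|P\|+w(q)\log\frac{eN}{m_q}.
\]

(2) We follow the method of \cite{BV}. The integer multiples of $G$ of degree less than $N$ form a lattice $\Lambda\subset\Z^N$ of rank $N-d$. Vaaler's theorem \cite{Va} states that every section of $[-\frac12,\frac12]^N$ by a linear subspace has volume at least $1$. By Minkowski's theorem, $\Lambda$ therefore contains a non-zero $P$ with $H(P)\leq(\det\Lambda)^{1/(N-d)}$. It remains to show that
\begin{equation}\label{eq:covol}
\log(\det\Lambda)^2\leq\sum_qm_qB_q .
\end{equation}

Let $V$ be the $d\times N$ matrix with rows $\bigl(\binom kj\zeta^{k-j}\bigr)_{0\leq k<N}$, where $\zeta$ runs over the distinct zeros of $G$ and $0\leq j<m_\zeta$. Let $V_0$ consist of its first $d$ columns. This is a confluent Vandermonde matrix, so
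\[
\log|\det V_0|^2=\sum_{\zeta\neq\zeta'}m_\zeta m_{\zeta'}\log|\zeta-\zeta'|=\sum_qm_qA_q,
\]
the first sum being over ordered pairs. We have $V_0^{-1}V=(I\mid T)$, where the columns of $T$ are the remainders of $z^d,\dots,z^{N-1}$ modulo $G$. These monomials minus their remainders form a basis of $\Lambda$. Hence
\[
(\det\Lambda)^2=\det(I+T^*T)=\det(I+TT^*)=\frac{\det(VV^*)}{|\det V_0|^2}.
\]
The squared length of the row of $V$ indexed by $(\zeta,j)$ is
\[
\sum_{k<N}\binom kj^2\leq\frac{N^{2j+1}}{(2j+1)\,j!^2}\leq\frac{4^jN^{2j+1}}{(2j+1)!}\leq\left(\frac{2eN}{2j+1}\right)^{2j+1}.
\]
Since $t\log t$ is convex, $\sum_{j<s}(2j+1)\log(2j+1)\geq s^2\log s$. As $2e<6$, Hadamard's inequality gives
\[
\log\det(VV^*)\leq\sum_\zeta m_\zeta^2\log\frac{6N}{m_\zeta}=\sum_qm_qw(q)\log\frac{6N}{m_q},
\]
and \eqref{eq:covol} follows.
\end{proof}

The next lemma expresses $B_q$ through the Laplacian. The important point is that the terms in $\log q$ cancel.

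\begin{lem}\label{lem:key}
There is a constant $C_0$ such that, for every $q\in\cS$,
\[
B_q\leq-\Delta w(q)+w(q)\left(\log\frac{C_0N}{Q\,w(q)}+2\rho(q)\right).
\]
\end{lem}

\begin{proof}
The discriminant of a cyclotomic polynomial satisfies
\[
\log|\disc\Phi_q|=\varphi(q)\bigl(\log q-\rho(q)\bigr).
\]
For squarefree $q<q'$, the number $|\Res(\Phi_q,\Phi_{q'})|$ equals $p^{\varphi(q)}$ if $q'=qp$ for a prime $p$, and equals $1$ otherwise \cite{Ap}. Therefore
\begin{align*}
A_q&=m_q\log|\disc\Phi_q|+\sum_{q'\neq q}m_{q'}\log|\Res(\Phi_q,\Phi_{q'})|\\
&=w(q)\bigl(\log q-\rho(q)\bigr)+\sum_{p\mid q}w(q/p)\log p+\sum_{\substack{p\nmid q\\p\leq Q/q}}w(qp)\frac{\log p}{p-1}\\
&=\Delta w(q)+w(q)\Biggl(2\log q-\rho(q)+\sum_{\substack{p\nmid q\\p\leq Q/q}}\frac{\log p}{p-1}\Biggr).
\end{align*}
By \eqref{eq:mertens}, the last sum is at least $\log(Q/q)-\rho(q)-O(1)$. Thus
\[
A_q\geq\Delta w(q)+w(q)\bigl(\log q+\log Q-2\rho(q)-O(1)\bigr).
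\]
On the other hand, $m_q\geq w(q)/q$, so the first term of $B_q$ is at most
\[
w(q)\bigl(\log q+\log(6N/w(q))\bigr).
\]
Subtracting proves the lemma.
\end{proof}

It remains to study the network. We first record some elementary sums.

\begin{lem}\label{lem:sums}
We have
\begin{equation}\label{eq:sums1}
\log Q\leq\av1\ll\log Q,\qquad\av{\rho^2}\ll\log Q,\qquad\max_{\cS}\rho\ll\log\log Q .
\end{equation}
Moreover, for every prime $p\leq Q$,
\begin{equation}\label{eq:sums2}
\sum_{\substack{q\in\cS,\ q>1\\p_-(q)=p}}\frac1{\varphi(q)}\ll\frac{\log Q}{p\log p},
\qquad\text{and hence}\qquad
\av{\log p_-}\ll\log Q\,\log\log Q .
\end{equation}
\end{lem}

\begin{proof}
The number $1/\varphi(q)$ is the sum of $1/k$ over the integers $k$ having the same prime factors as $q$. So
\[
\sum_{k\leq Q}\frac1k\leq\av1\leq\prod_{p\leq Q}\frac p{p-1}.
\]
For squarefree $r$, the multiples of $r$ contribute at most $\av1/\varphi(r)$ to $\av 1$. Expanding the square now gives
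\[
\av{\rho^2}\leq\av1\Biggl(\sum_p\frac{\log^2p}{(p-1)^3}+\Bigl(\sum_p\frac{\log p}{(p-1)^2}\Bigr)^2\Biggr)\ll\log Q .
\]
The primes $p\leq\log Q$ contribute $O(\log\log Q)$ to $\rho(q)$, and the others contribute at most $\log q/(\log Q-1)\ll1$.

The first sum in \eqref{eq:sums2} is at most $\frac1{p-1}\prod_{p<p'\leq Q}\frac{p'}{p'-1}$, where $p'$ is prime, and \eqref{eq:mertens} gives the stated bound. To obtain the second estimate, multiply by $\log p$, sum over $p$, and add the term $\log Q$ coming from $q=1$.
\end{proof}

The last two lemmas bound the effective conductance from above and from below.

\begin{lem}\label{lem:test}
The function
\[
f(q)=\frac{1+\log\log p_-(q)}{1+\log\log Q}
\]
satisfies $f(1)=1$ and $1/\log\log Q\ll f\leq1$ on $\cS$, and
\[
\av{f^2}\ll\frac{\log Q}{(\log\log Q)^2},\qquad\cD(f)\ll\frac{\log Q}{\log\log Q}.
\]
\end{lem}

\begin{proof}
The pointwise bounds hold because $1+\log\log2>0$. The bound for $\av{f^2}$ follows from \eqref{eq:sums2} and the convergence of $\sum_p(1+\log\log p)^2/(p\log p)$.

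By \eqref{eq:mertens}, the sum of $\log p/(p-1)$ over the primes with $\log p\leq u$ is $O(u)$ for all $u>0$. Splitting into the ranges $e^{-j-1}\log t<\log p\leq e^{-j}\log t$, we find for $t\geq2$ that
\[
\sum_{p<t}\frac{\log p}{p-1}\left(\log\frac{\log t}{\log p}\right)^2\ll\sum_{j\geq0}(j+1)^2e^{-j}\log t\ll\log t .
\]
The function $f$ changes along an edge $(q,qp)$ only if $p<p_-(q)$. Applying the last estimate with $t=p_-(q)$, and then \eqref{eq:sums2}, gives
\[
\cD(f)\ll\frac{\av{\log p_-}}{(\log\log Q)^2}\ll\frac{\log Q}{\log\log Q}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:hardy}
Every real function $\psi$ on $\cS$ with $\psi(1)=0$ satisfies
\[
\av{|\psi|}^2\ll\log Q\,\log\log Q\cdot\cD(\psi).
\]
\end{lem}

\begin{proof}
For $r\in\cS$ with $r>1$, put $\nabla\psi(r)=\psi(r)-\psi(r/p_-(r))$. Join $q$ to $1$ by removing its prime factors in increasing order. This shows that $\psi(q)$ is the sum of $\nabla\psi(r)$ over the factorizations $q=rt$ in which $r>1$ and every prime factor of $t$ is less than $p_-(r)$. For fixed $r$, the sum of $1/\varphi(t)$ over such $t$ is at most $\prod_{p<p_-(r)}\frac p{p-1}\ll\log p_-(r)$. Therefore
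\[
\av{|\psi|}\ll\sum_{r\in\cS,\ r>1}|\nabla\psi(r)|\frac{\log p_-(r)}{\varphi(r)}\leq\cD(\psi)^{1/2}\av{\log p_-}^{1/2}.
\]
The last step is the Cauchy--Schwarz inequality, since $\log p_-(r)/\varphi(r)$ is the weight in $\cD$ of the edge $(r/p_-(r),r)$. Now apply \eqref{eq:sums2}.
\end{proof}

\section{Multiplicity results for integer polynomials}\label{sect:results}

In the first two subsections we write
\[
X=N/m\geq16,\qquad L=\log X,\qquad \ell=\log L\geq1 .
\]

\subsection{Polynomials with a zero of high order}

\begin{proof}[Proof of Theorem~\ref{thm:construct}]
With $G=(z-1)^m$, Lemma~\ref{lem:twouses}(2) gives a polynomial with
\begin{equation}\label{eq:box}
\log H(P)\leq\frac{m^2\log(6X)}{2(N-m)} .
\end{equation}
This is enough when $X$ is bounded, so we may assume that $X$ exceeds a large constant. If $m^2L<N$, the right side of \eqref{eq:box} is at most
\[
\frac{1+(\log6)/L}{2(1-1/X)}<\log2 .
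\]
Then $H(P)=1$, and the theorem holds. We may therefore also assume that $m^2L\geq N$, that is, $m\geq X/L$.

Take $Q=X/L^2$. Then $Q\geq16$, $Q\leq m/L$, $\log Q\asymp L$ and $\log\log Q\asymp\ell$. With $f$ as in Lemma~\ref{lem:test}, choose
\[
m_q=\left\lceil\frac{mf(q)}{\varphi(q)}\right\rceil\qquad(q\in\cS).
\]
Thus $m_1=m$, so $(z-1)^m$ divides $G$. Also $w=mf+\eta$ with $0\leq\eta<Q$. In particular
\[
d=\sum_{q\in\cS}w(q)\leq Q(m+Q)\leq2Qm=\frac{2N}{L^2}\leq\frac N2 .
\]

Since $w\geq mf\gg m/\ell$, we have $N/(Qw(q))\ll L^2\ell$. Together with \eqref{eq:sums1}, this gives
\[
\log\frac{C_0N}{Q\,w(q)}+2\rho(q)\leq C_1\ell\qquad(q\in\cS)
\]
for a constant $C_1$. Lemma~\ref{lem:key} and \eqref{eq:green} now yield
\begin{equation}\label{eq:energy}
\sum_qm_qB_q=\av{wB}\leq\cD(w)+C_1\ell\av{w^2}.
\end{equation}

The rounding error $\eta$ is harmless. The weights of the edges whose larger vertex is $r$ add up to $\log r/\varphi(r)$, so
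\[
\cD(\eta)\leq Q^2\av1\log Q\ll Q^2L^2\leq m^2,\qquad\av{\eta^2}\leq Q^2\av1\ll m^2 .
\]
By Lemma~\ref{lem:test}, it follows that
\[
\cD(w)\leq2m^2\cD(f)+2\cD(\eta)\ll\frac{m^2L}{\ell},\qquad
\av{w^2}\leq2m^2\av{f^2}+2\av{\eta^2}\ll\frac{m^2L}{\ell^2}.
\]
The right side of \eqref{eq:energy} is therefore $O(m^2L/\ell)$. Since $N-d\geq N/2$, Lemma~\ref{lem:twouses}(2) completes the proof.
\end{proof}

\subsection{General integer polynomials}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Write $\lambda=\log\|P\|$, and let $\alpha\neq0$ be the root in question.

\medskip\noindent\emph{The case $\alpha=1$.}
Suppose that
\begin{equation}\label{eq:contra}
\lambda\leq\varepsilon^2\,\frac{m^2}N\,\frac L{\ell^2}
\end{equation}
for some $0<\varepsilon<1$. We shall reach a contradiction if $\varepsilon$ is less than a suitable absolute constant.

Take $Q=X\ell$, so that $L\leq\log Q\ll L$ and $\log\log Q\asymp\ell$. Let $m_q$ be the exact multiplicity of $\Phi_q$ in $P$, and now put $f=w/m$. Then $f\geq0$ and $f(1)\geq1$. As $M(P)\geq1$, the estimates \eqref{eq:budget} and \eqref{eq:contra} give
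\[
\av{f^2}=\frac1{m^2}\sum_{q\in\cS}\varphi(q)m_q^2\leq\frac{24N\lambda}{m^2}\ll\frac{\varepsilon^2L}{\ell^2}.
\]
By \eqref{eq:sums1} and the Cauchy--Schwarz inequality, we deduce
\begin{equation}\label{eq:small}
\av f\ll\frac{\varepsilon L}\ell,\qquad\av{\rho f}\ll\frac{\varepsilon L}\ell,\qquad\av{\sqrt f}\leq\av1^{1/2}\av f^{1/2}\ll L\sqrt{\frac\varepsilon\ell}.
\end{equation}

Next we combine Lemma~\ref{lem:twouses}(1) with Lemma~\ref{lem:key} and divide by $m$. Since $N/(Qm)=1/\ell$, and $\log t\leq\sqrt t$ for all $t>0$, we obtain
\begin{align*}
\Delta f(q)&\leq\frac{\varphi(q)\lambda}m+f(q)\log\frac{C_0}{\ell f(q)}+2\rho(q)f(q)\\
&\leq\frac{\varphi(q)\lambda}m+\sqrt{\frac{C_0f(q)}\ell}+2\rho(q)f(q)=:b(q).
\end{align*}
The function $b$ is non-negative. Its first term contributes at most $Q\lambda/m\leq\varepsilon^2L/\ell$ to $\av b$. Hence \eqref{eq:small} gives
\[
\av b\ll\sqrt\varepsilon\,\frac L\ell .
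\]

Put $\psi=\max(1-f,0)$, so that $0\leq\psi\leq1$ and $\psi(1)=0$. The map $t\mapsto\max(1-t,0)$ is non-increasing and $1$-Lipschitz. Comparing the sums edge by edge, we see that $\cD(\psi)\leq-\cD(f,\psi)$. By \eqref{eq:green},
\[
\cD(\psi)\leq\av{\psi\,\Delta f}\leq\av b\ll\sqrt\varepsilon\,\frac L\ell .
\]
Lemma~\ref{lem:hardy} then gives $\av\psi^2\ll\sqrt\varepsilon\,L^2$. But $\av\psi\geq\av1-\av f\geq L/2$ for small $\varepsilon$, by \eqref{eq:sums1} and \eqref{eq:small}. These two estimates are incompatible when $\varepsilon$ is small enough.

\medskip\noindent\emph{The case where $\alpha$ is a primitive $k$th root of unity.}
All $\varphi(k)$ conjugates of $\alpha$ have multiplicity at least $m$. If $\varphi(k)>\sqrt X/16$, then \eqref{eq:budget} gives $N\lambda\gg m^2\sqrt X\gg m^2L$, which suffices.

Otherwise define $\widetilde P\in\Z[z]$ by
\[
\widetilde P(z^k)=\prod_{\omega^k=1}P(\omega z).
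\]
This polynomial is non-zero, has degree at most $N$, satisfies $\log\|\widetilde P\|\leq k\lambda$, and vanishes at $1$ to order at least $\varphi(k)m$. Since $16\sqrt X\leq N/(\varphi(k)m)\leq X$, the first case applies and gives
\[
k\lambda\gg\varphi(k)^2\,\frac{m^2}N\,\frac L{\ell^2}.
\]
The result follows from the inequality $\varphi(k)^2\geq k/2$.

\medskip\noindent\emph{The case where $\alpha$ is not a root of unity.}
Let $F$ be the minimal polynomial of $\alpha$ over $\Z$. By Gauss's lemma $F^m$ divides $P$ in $\Z[z]$, so $\deg F\leq X$ and $m\log M(F)\leq\lambda$. Dobrowolski's theorem \cite{Dob} gives $\log M(F)\gg(\log(3\deg F))^{-3}$ whenever $\alpha$ is neither zero nor a root of unity. Hence
\[
\lambda\gg\frac m{(\log(3X))^3}=\frac{m^2}N\,\frac X{(\log(3X))^3}\gg\frac{m^2}NL .\qedhere
\]
\end{proof}

\subsection{Polynomials of prescribed height}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
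Write $h=\log(2H)=N/Y$, and let $R_1$ and $R_2$ be the right sides of \eqref{eq:mainlower} and \eqref{eq:mainupper}. Thus
\[
R_1=N\sqrt{\frac{\log\log Y}{Y\log Y}},\qquad R_2=\frac{N\log\log Y}{\sqrt{Y\log Y}} .
\]
Since $\log\log Y\leq\sqrt{\log Y}$, both numbers lie between $N/Y$ and $N/\sqrt Y$.

Let $0<c\leq1/4$ be a small constant. If $cR_1<2$, the polynomial $z-1$ proves \eqref{eq:mainlower}. Otherwise take $m=\lfloor cR_1\rfloor\geq cR_1/2$. Then $16\leq4\sqrt Y\leq N/m\leq2Y/c$, and Theorem~\ref{thm:construct} provides a non-zero multiple $P$ of $(z-1)^m$ with
\[
\log H(P)\ll\frac{c^2R_1^2}N\,\frac{\log(2/c)\log Y}{\log\log Y}=c^2\log(2/c)\,h .
\]
For small $c$ this gives $H(P)\leq e^{h/2}=\sqrt{2H}<H+1$. As $H(P)$ is an integer, \eqref{eq:mainlower} follows.

Now let $H\geq N$. Every $P$ under consideration satisfies
\[
\log\|P\|\leq\log\bigl((N+1)H\bigr)\leq2h .
\]
Let $K\geq2$ be a large constant and put $m=\lceil KR_2\rceil$. Since $R_2\geq h\geq\log2$, we have $m\leq2KR_2$. If $m>N/16$, then $m(N,H)\leq N<32KR_2$, as required.

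Otherwise $\max\bigl(16,\sqrt Y/(2K)\bigr)\leq N/m\leq Y$, so that $\log(N/m)\gg\log Y/\log(2K)$. If $P$ had a non-zero root of multiplicity at least $m$, Theorem~\ref{thm:bound} would give
\[
2h\gg\frac{K^2R_2^2}N\,\frac{\log Y}{\log(2K)(\log\log Y)^2}=\frac{K^2}{\log(2K)}\,h .
\]
This is false for large $K$. Hence $m(N,H)<m\leq2KR_2$, which proves \eqref{eq:mainupper}.
\end{proof}

\begin{example}
Hughes and Nikeghbali \cite{HN} consider random polynomials of degree $N$ whose coefficients lie in $\{\pm1,\dots,\pm N\}$ and have an arbitrary joint law. The Erd\H{o}s--Tur\'an inequality allows such a polynomial to have a zero of multiplicity of order $\sqrt{N\log N}$. By Theorem~\ref{thm:main}, every zero of every realization has multiplicity $O(\sqrt N\log\log N)$.
\end{example}

\begin{example}
Separate the positive and negative coefficients of a polynomial of height one divisible by $(z-1)^m$. Theorem~\ref{thm:main} then shows that, for large $m$, the Prouhet--Tarry--Escott system
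\[
\sum_{a\in A}a^j=\sum_{b\in B}b^j\qquad(0\leq j<m)
\]
has a solution in disjoint non-empty sets $A,B$ of positive integers, all of which are $O(m^2\log m/\log\log m)$. The box principle gives $O(m^2\log m)$.
\end{example}

\begin{example}
Let $b_1,\dots,b_m$ be positive integers, not necessarily distinct, with mean $X\geq16$. Theorem~\ref{thm:bound} gives
\[
\log\Bigl\|\prod_{i=1}^m(1-z^{b_i})\Bigr\|\gg\frac mX\,\frac{\log X}{(\log\log X)^2}.
\]
The classical Vandermonde product $\prod_{1\leq i<j\leq r}(1-z^{j-i})$ has $m=r(r-1)/2$ and $X=(r+1)/3$, and its norm is at most $r^{r/2}$ by Hadamard's inequality. So the estimate is best possible apart from the double logarithms.
\end{example}

\begin{rem}
We have not found the exact order of $m(N,H)$. For $H\geq N$, a factor $\sqrt{\log\log Y}$ separates \eqref{eq:mainlower} from \eqref{eq:mainupper}. For $H=1$, Theorem~\ref{thm:bound} does not improve the bound $O(\sqrt N)$ of \cite{BEK} for the zero at $1$. The largest order of vanishing at $1$ for coefficients in $\{-1,0,1\}$ is thus known to lie between constant multiples of $\sqrt{N\log\log N/\log N}$ and $\sqrt N$.
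\end{rem}

\begin{thebibliography}{99}

\bibitem{AGGK} X. Allamigeon, S. Gaubert, J. Grand-Cl\'ement and R. Katz, \emph{Sharper bounds on the thresholds for sensitive and Blackwell optimality}, arXiv:2610.10295.

\bibitem{Am} F. Amoroso, \emph{Polynomials with prescribed vanishing at roots of unity}, Boll. Un. Mat. Ital. B (7) \textbf{9} (1995).

\bibitem{AM} F. Amoroso and M. Mignotte, \emph{On the distribution of the roots of polynomials}, Ann. Inst. Fourier \textbf{46} (1996), 1275--1291.

\bibitem{Ap} T. M. Apostol, \emph{Resultants of cyclotomic polynomials}, Proc. Amer. Math. Soc. \textbf{24} (1970), 457--462.

\bibitem{BP} A. Bloch and G. P\'olya, \emph{On the roots of certain algebraic equations}, Proc. London Math. Soc. \textbf{33} (1932), 102--114.

\bibitem{BV} E. Bombieri and J. D. Vaaler, \emph{Polynomials with low height and prescribed vanishing}, in: Analytic Number Theory and Diophantine Problems, Progr. Math. \textbf{70}, Birkh\"auser, 1987, 53--73.

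\bibitem{Bor} P. Borwein, \emph{Computational Excursions in Analysis and Number Theory}, Springer, 2002.

\bibitem{BEK} P. Borwein, T. Erd\'elyi and G. K\'os, \emph{Littlewood-type problems on $[0,1]$}, Proc. London Math. Soc. \textbf{79} (1999), 22--46.

\bibitem{BEK2} P. Borwein, T. Erd\'elyi and G. K\'os, \emph{The multiplicity of the zero at $1$ of polynomials with constrained coefficients}, Acta Arith. \textbf{159} (2013), 387--395.

\bibitem{BM} P. Borwein and M. J. Mossinghoff, \emph{Polynomials with height $1$ and prescribed vanishing at $1$}, Experiment. Math. \textbf{9} (2000), 425--433.

\bibitem{Boyd} D. W. Boyd, \emph{On a problem of Byrnes concerning polynomials with restricted coefficients}, Math. Comp. \textbf{66} (1997), 1697--1703.

\bibitem{Dob} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. \textbf{34} (1979), 391--401.

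\bibitem{Dub} A. Dubickas, \emph{On the order of vanishing at $1$ of a polynomial}, Lithuanian Math. J. \textbf{39} (1999).

\bibitem{Erd} T. Erd\'elyi, \emph{On the multiplicity of the zeros of polynomials with constrained coefficients}, survey, 2019.

\bibitem{ET} P. Erd\H{o}s and P. Tur\'an, \emph{On the distribution of roots of polynomials}, Ann. of Math. \textbf{51} (1950), 105--119.

\bibitem{HN} C. P. Hughes and A. Nikeghbali, \emph{The zeros of random polynomials cluster uniformly near the unit circle}, Compos. Math. \textbf{144} (2008), 734--746.

\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

\bibitem{Pri} I. E. Pritsker, \emph{Small polynomials with integer coefficients}, J. Anal. Math. \textbf{96} (2005), 151--190.

\bibitem{Schur} I. Schur, \emph{Untersuchungen \"uber algebraische Gleichungen I}, Sitzungsber. Preuss. Akad. Wiss. Phys.-Math. Kl. (1933), 403--428.

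\bibitem{Va} J. D. Vaaler, \emph{A geometric inequality with applications to linear forms}, Pacific J. Math. \textbf{83} (1979), 543--553.

\end{thebibliography}

\end{document}
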